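\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\e}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{openpb}[theorem]{Open Problem}

\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Tangent planes of varifolds]{Uniqueness of tangent planes of varifolds\\ outside a set of codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $m$-dimensional varifolds with locally bounded first variation, in any codimension and with no assumption on the multiplicity. We prove that, outside a set of Hausdorff dimension at most $m-1$, such a varifold has a unique tangent plane at every point of positive density, and that these points lie on countably many $C^1$ submanifolds. We also determine the largest possible dimension of the set where the tilt-excess fails to decay at a given rate $r^{2\alpha}$, with $\alpha<1/2$.

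For stationary varifolds, we show that the tangent plane has half a derivative in $L^2$, in the sense of Nikolskii. The estimate is sharp in the scale and in the mass, and its constant does not depend on the codimension.

All these results follow from a lower bound for the first variation along the Riesz field generated by the varifold itself. Its proof rests on a positive definite, matrix-valued kernel on the Grassmannian.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Varifolds are the generalized surfaces obtained as limits of submanifolds under bounds on the area and on the mean curvature. Let $1\le m<N$, and let $\G$ be the set of $m$-dimensional linear subspaces of $\R^N$, each identified with the matrix of its orthogonal projection. An $m$-varifold in an open set $\Omega\subset\R^N$ is a Radon measure $V$ on $\Omega\times\G$. Its weight $\|V\|$ is its marginal on $\Omega$, and its first variation is
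\[
\delta V(X):=\int S:DX(x)\,dV(x,S),\qquad X\in C^1_c(\Omega,\R^N).
\]
Here $A:B:=\tr(A^TB)$, and $|A|$ will denote the corresponding norm. The varifold is stationary if $\delta V=0$. It has locally bounded first variation if $\delta V$ is a vector-valued Radon measure, whose total variation is then denoted by $\|\delta V\|$. We refer to \cite{All72,Sim83} for the general theory.

The behavior of $V$ near a point $x$ is described by the rescaled varifolds $V_{x,t}$, given by
\[
\int f\,dV_{x,t}:=\frac1{t^m}\int f\Big(\frac{y-x}{t},S\Big)\,dV(y,S),
\]
and by the density
\[
\Theta(x):=\lim_{t\searrow0}\frac{\|V\|(B_t(x))}{\omega_mt^m},
\]
where balls are open and $\omega_m$ is the volume of the unit ball of $\R^m$. The upper density $\Theta^*(x)$ is the corresponding upper limit. We say that $V$ \emph{has the tangent plane $T$ at $x$} if $\Theta(x)\in(0,+\infty)$ and
\[
V_{x,t}\longrightarrow\Theta(x)\,\mathbf v(T)\qquad\mbox{as }t\searrow0,
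\]
where $\mathbf v(T)$ is the plane $T$ with multiplicity one. The whole family is required to converge, so this notion includes the uniqueness of the blow-up.

By Allard's rectifiability theorem \cite[5.5]{All72}, a varifold with locally bounded first variation has a tangent plane at $\cH^m$-almost every point of $\{\Theta^*>0\}$. The behavior at almost every point has since been understood in great detail, mainly for integral varifolds: see \cite{Bra78,Sch04,KM17} for the decay of the tilt-excess, and \cite{Men13,San21,BDF25} for rectifiability of higher order.

Much less is known about the size of the exceptional set. Two planes crossing along an $(m-1)$-dimensional subspace show that its dimension can be $m-1$. This is also the largest possible value when $V$ lies in a fixed plane, since the multiplicity is then a function of bounded variation (see \cite[Section~3.7]{AFP00}). For stationary varifolds, the classical stratification bounds by $m-1$ the dimension of the set where \emph{no} blow-up is a plane. It gives no information on the points at which the approximating plane keeps turning as the scale decreases. One is thus led to the following question.

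\begin{openpb}\label{PB}
Let $V$ be an $m$-varifold with locally bounded first variation. Does $V$ have a tangent plane at every point of $\{\Theta^*>0\}$ outside a set of Hausdorff dimension at most $m-1$?
\end{openpb}

We do not know a source that states the question in exactly this form, but it joins two classical problems. The first is the uniqueness of tangent varifolds \cite[\S42]{Sim83}. Uniqueness holds for stationary one-dimensional varifolds with density bounded from below \cite{AA76}, and it can fail at a point for stationary rectifiable varifolds \cite{Kol15}. The second is the conjecture that the singular set of a stationary integral varifold has dimension at most $m-1$ (see \cite{BDF25}). This conjecture has recently been proved in the preprint \cite{OAI26b}, following the almost everywhere regularity result of \cite{OAI26a}. In particular, \cite{OAI26b} answers Open Problem~\ref{PB} when $V$ is both stationary and integral.

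The general case cannot be reached by proving smoothness, because an integral varifold with bounded mean curvature may have a singular set of positive $\cH^m$ measure \cite[6.1]{Bra78}. Moreover, noninteger multiplicities occur naturally in codimension higher than one, for instance in the concentration of energy for harmonic maps \cite{Lin99} and for the Ginzburg--Landau equations \cite{PS23}. To our knowledge, in these situations no bound smaller than $m$ was available for the dimension of the exceptional set when $m\ge2$.

In this paper we answer Open Problem~\ref{PB} affirmatively, for all $m$ and $N$. The proofs do not use \cite{OAI26a,OAI26b}, nor any regularity theorem.

\subsection{Uniqueness of tangent planes}
Our main result is the following.

\begin{theorem}\label{UNIQUE}
Let $V$ be an $m$-varifold with locally bounded first variation in an open set $\Omega\subset\R^N$.

Then there exists a set $\Sigma\subset\Omega$, of Hausdorff dimension at most $m-1$, such that at every $x\in\Omega\setminus\Sigma$ the density $\Theta(x)$ exists and is finite, and either $\Theta(x)=0$ or $V$ has a tangent plane $T_x$ at $x$.
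\end{theorem}

The null set in Allard's rectifiability theorem can be reduced in the same way.

\begin{theorem}\label{COVER}
In Theorem~\ref{UNIQUE}, the set $\Sigma$ can be chosen with the following additional property. There are countably many $m$-dimensional submanifolds $M_i\subset\R^N$ of class $C^1$ such that every $x\in\Omega\setminus\Sigma$ with $\Theta(x)>0$ belongs to some $M_i$ whose tangent space at $x$ is $T_x$.
\end{theorem}

In these statements $V$ need not be rectifiable, and $\delta V$ may be singular with respect to $\|V\|$. The bound $m-1$ in Theorem~\ref{UNIQUE} is optimal already for stationary integral varifolds. We do not decide whether $\Sigma$ can be taken to be $\sigma$-finite for $\cH^{m-1}$.

\subsection{Decay of the tilt-excess}
The tangent plane is approached at a H\"older rate. A better rate requires a larger exceptional set, according to the following rule.

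\begin{theorem}\label{RATES}
Let $V$ be as in Theorem~\ref{UNIQUE} and let $\alpha\in(0,1/2)$.

Then there exists a set $\Sigma_\alpha\subset\Omega$, of Hausdorff dimension at most $m-1+2\alpha$, such that at every $x\in\Omega\setminus\Sigma_\alpha$ with $\Theta^*(x)>0$ the varifold has a tangent plane $T_x$, and
\begin{equation}\label{DECAY}
\limsup_{t\searrow0}\frac1{t^{m+2\alpha}}\int_{B_t(x)\times\G}|S-T_x|^2\,dV(y,S)<+\infty.
\end{equation}
\end{theorem}

The value $m-1+2\alpha$ is optimal for every $\alpha$, even among stationary varifolds (see Appendix~\ref{APP}).

\subsection{A kernel inequality for the first variation}
For $r>0$, consider the regularized Riesz kernel
\[
K_r(z):=\frac{z}{(|z|^2+r^2)^{(m+1)/2}}.
\]
We deform a varifold along the field $K_r*\|V\|$ generated by its own weight. The resulting first variation is a double integral whose integrand changes sign. Nevertheless, it is always nonnegative, and it controls the mutual tilt of nearby planes.

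\begin{theorem}\label{KERNEL}
Let $V$ be a compactly supported $m$-varifold in $\R^N$ and let $r>0$.

Then
\begin{equation}\label{MAIN}
\frac12\iint\frac{r^2\,|S-T|^2}{(|x-y|^2+r^2)^{(m+3)/2}}\,dV(x,S)\,dV(y,T)\le\delta V\big(K_r*\|V\|\big).
\end{equation}
\end{theorem}

Testing the first variation with a radial field and then integrating over its center is a known device. It appears, for instance, in Simon's proof of the Sobolev inequality on surfaces, presented in \cite{Top08}. Double integrals against positive definite kernels are used for currents in \cite{BP71} and for varifolds in \cite{CT13}. What we add is a splitting of the matrix $(S+T)/2$ into a positive definite kernel on $\G\times\G$ and a nonnegative remainder whose trace is at least $m+1$ times its largest eigenvalue (Proposition~\ref{SPLIT}). The kernel combines all the exterior powers of $S$ and $T$, with weights given by the Beta function.

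\subsection{Sharp estimates for stationary varifolds}
For stationary varifolds, inequality \eqref{MAIN} can be localized without loss. This gives an a priori estimate for the tangent plane in terms of the mass alone.

\begin{theorem}\label{STAT}
Let $V$ be a stationary $m$-varifold in $B_4\subset\R^N$, with $\Lambda:=\|V\|(B_4)<+\infty$.

Then there exists $C>0$, depending only on $m$, such that, for every $r>0$,
\begin{equation}\label{HALF}
\iint_{\{x,y\in B_1,\ |x-y|<r\}}|S-T|^2\,dV(x,S)\,dV(y,T)\le C\Lambda^2r^{m+1}.
\end{equation}
\end{theorem}

Both powers on the right-hand side are optimal (see Appendix~\ref{APP}). Integrating \eqref{HALF} in $r$, one finds that
\[
\iint_{\{x,y\in B_1\}}\frac{|S-T|^2}{|x-y|^{m+2s}}\,dV(x,S)\,dV(y,T)\le\frac{C\Lambda^2}{1-2s}\qquad\mbox{for all }s\in(0,1/2).
\]
In particular, the area of a minimal submanifold of any codimension controls its Gauss map in $H^s$ for all $s<1/2$.

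Theorem~\ref{STAT} also has consequences for the optimal tilt-excess
\[
E(x,r):=\min_{P\in\G}\frac1{r^m}\int_{B_r(x)\times\G}|S-P|^2\,dV(y,S).
\]

\begin{corollary}\label{COUNT}
In the setting of Theorem~\ref{STAT}, let $X:=\{x\in B_{1/2}:\Theta(x)\ge1\}$.

Then there exists $C>0$, depending only on $m$, such that the following statements hold for all $r\in(0,1/2]$ and $\e>0$:
\begin{enumerate}
\item[(i)] $\int_{B_{1/2}}E(x,r)\,d\|V\|(x)\le C\Lambda^2r$.
\item[(ii)] The set $\{x\in X:E(x,r)\ge\e\}$ can be covered by at most $C\Lambda^2\e^{-1}r^{1-m}$ balls of radius $2r$.
\item[(iii)] $\cH^{m-1}\big(\{x\in X:\liminf_{t\searrow0}E(x,t)>\e\}\big)\le C\Lambda^2\e^{-1}$.
\end{enumerate}
\end{corollary}

The closest earlier estimates that we know are those of Naber and Valtorta \cite{NV20}, which apply to the strata of every dimension. They concern points at which the varifold is far from symmetric at \emph{all} scales between $r$ and $1$, and their constants depend on $N$, $\Lambda$ and $\e$ in a nonexplicit way. Statement (ii) concerns only the dimension $m-1$ and measures flatness by the tilt. On the other hand, it involves a single scale and gives the dependence on $\Lambda$ and $\e$.

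\subsection{Organization of the paper}
Section~\ref{SEC-ALG} contains the construction of the kernel on the Grassmannian, from which Theorem~\ref{KERNEL} is deduced in Section~\ref{SEC-KER}. Theorems~\ref{UNIQUE} and~\ref{RATES} are proved together in Section~\ref{SEC-UNI}, and Theorem~\ref{COVER} in Section~\ref{SEC-COV}. Stationary varifolds are treated in Section~\ref{SEC-STAT}. The examples showing optimality are collected in Appendix~\ref{APP}.

\section{A positive definite kernel on the Grassmannian}\label{SEC-ALG}

This section is purely algebraic, and is devoted to the following decomposition. We write $a\odot b:=\frac12(a\otimes b+b\otimes a)$ for $a,b\in\R^N$.

\begin{proposition}\label{SPLIT}
There exist finitely many continuous maps $v_\ell:\G\to\R^N$ such that, for all $S,T\in\G$, the symmetric matrix
\begin{equation}\label{DEFR}
R(S,T):=\frac{S+T}2-\sum_\ell v_\ell(S)\odot v_\ell(T)
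\end{equation}
satisfies
\begin{equation}\label{PINCH}
0\le R(S,T)\le\frac{\tr R(S,T)}{m+1}\,I\qquad\mbox{and}\qquad\tr R(S,T)\ge\frac12|S-T|^2.
\end{equation}
\end{proposition}

We compute with the principal angles of two planes. Given $S,T\in\G$, the singular value decomposition provides orthonormal bases $a_1,\dots,a_m$ of $S$ and $b_1,\dots,b_m$ of $T$ such that
\begin{equation}\label{ANGLES}
a_i\cdot b_k=c_i\,\delta_{ik},\qquad c_i\in[0,1].
\end{equation}
We set
\[
s_i:=1-c_i^2,\qquad Q_i(t):=\prod_{k\ne i}(1-ts_k),\qquad\beta_i:=\int_0^1Q_i(t)\,dt\in[0,1],
\]
where an empty product equals $1$. Note that
\begin{equation}\label{DIST}
|S-T|^2=2m-2\tr(ST)=2\sum_{i=1}^ms_i.
\end{equation}

\begin{lemma}\label{FACTOR}
There exist finitely many continuous maps $v_\ell:\G\to\R^N$ such that, for all $S,T\in\G$ and all bases as in \eqref{ANGLES},
\[
\sum_\ell v_\ell(S)\otimes v_\ell(T)=\sum_{i=1}^mc_i\beta_i\,a_i\otimes b_i.
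\]
\end{lemma}

\begin{proof}
For $j\in\{0,\dots,m-1\}$, $S\in\G$ and $\xi\in\R^N$, we define the linear map
\[
L_j(S,\xi):\textstyle\bigwedge^j\R^N\to\bigwedge^{j+1}\R^N,\qquad L_j(S,\xi)\,\omega:=S\xi\wedge\big(\bigwedge^jS\big)\omega.
\]
It is linear in $\xi$ and polynomial in the entries of $S$.

For $J\subset\{1,\dots,m\}$, let $a_J$ and $b_J$ be the ordered exterior products of the corresponding basis vectors, and let $c_J:=\prod_{k\in J}c_k$. The map $\bigwedge^jS$ is the orthogonal projection onto the span of the $a_J$ with $\#J=j$. Hence
\[
L_j(S,\xi)\,\omega=\sum_{\#J=j}\ \sum_{i\notin J}(\xi\cdot a_i)\,\langle\omega,a_J\rangle\,a_i\wedge a_J,
\]
and the same formula holds for $T$ with the vectors $b_i$. By \eqref{ANGLES}, we have $\langle a_J,b_{J'}\rangle=c_J\delta_{JJ'}$, and $\langle a_i\wedge a_J,b_k\wedge b_J\rangle=c_ic_J\delta_{ik}$ for $i,k\notin J$. The Hilbert--Schmidt product of the two maps is therefore
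\[
\big\langle L_j(S,\xi),L_j(T,\eta)\big\rangle=\sum_{i=1}^m(\xi\cdot a_i)(\eta\cdot b_i)\,c_i\sum_{\#J=j,\ i\notin J}c_J^2.
\]

Now let $w_j:=\int_0^1t^j(1-t)^{m-1-j}\,dt>0$. Expanding $Q_i(t)=\prod_{k\ne i}(1-t+tc_k^2)$ and integrating, we find that
\[
\beta_i=\sum_{j=0}^{m-1}w_j\sum_{\#J=j,\ i\notin J}c_J^2.
\]
Consequently,
\begin{equation}\label{GRAM}
\sum_{j=0}^{m-1}w_j\big\langle L_j(S,\xi),L_j(T,\eta)\big\rangle=\sum_{i=1}^mc_i\beta_i\,(\xi\cdot a_i)(\eta\cdot b_i).
\end{equation}
In the standard bases of the exterior powers, each entry of each matrix $\sqrt{w_j}\,L_j(S,\xi)$ has the form $v_\ell(S)\cdot\xi$, with $v_\ell$ polynomial in $S$. The left-hand side of \eqref{GRAM} is then $\sum_\ell(v_\ell(S)\cdot\xi)(v_\ell(T)\cdot\eta)$, and the claim follows.
\end{proof}

The largest eigenvalue of the remainder will be controlled by an elementary inequality.

\begin{lemma}\label{CONCAVE}
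Let $f:[0,1]\to[0,+\infty)$ be concave, with $f(0)=0$.

Then $\int_0^1(3-4t)f(t)\,dt\ge0$.
\end{lemma}

\begin{proof}
The function $f(t)/t$ is nonincreasing. If $\tau\ge0$ is its value at $t=3/4$, then $(3-4t)(f(t)-\tau t)\ge0$ on $[0,1]$. Thus
\[
\int_0^1(3-4t)f(t)\,dt\ge\tau\int_0^1(3-4t)\,t\,dt=\frac\tau6\ge0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{SPLIT}]
We take the maps of Lemma~\ref{FACTOR} and write $R:=R(S,T)$.

We begin by diagonalizing $R$. By \eqref{ANGLES}, the $2m$ vectors
\[
p_i:=\frac{a_i+b_i}2\qquad\mbox{and}\qquad q_i:=\frac{a_i-b_i}2
\]
are mutually orthogonal, with $|p_i|^2=(1+c_i)/2$ and $|q_i|^2=(1-c_i)/2$. In addition,
\[
\frac{a_i\otimes a_i+b_i\otimes b_i}2=p_i\otimes p_i+q_i\otimes q_i\qquad\mbox{and}\qquad a_i\odot b_i=p_i\otimes p_i-q_i\otimes q_i.
\]
It follows that
\[
R=\sum_{i=1}^m\Big((1-c_i\beta_i)\,p_i\otimes p_i+(1+c_i\beta_i)\,q_i\otimes q_i\Big)\ge0,
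\]
and that the nonzero eigenvalues of $R$ are among the numbers
\[
\lambda_i^\pm:=\frac{(1\mp c_i\beta_i)(1\pm c_i)}2=\frac{1-c_i^2\beta_i\pm c_i(1-\beta_i)}2.
\]
Since $\beta_i\le1$, we have $\lambda_i^-\le\lambda_i^+$. For the same reason, and by \eqref{DIST},
\[
\tr R=\sum_{i=1}^m(1-c_i^2\beta_i)\ge\sum_{i=1}^ms_i=\frac12|S-T|^2.
\]

Next we compute the trace exactly. Let $H(t):=\prod_{k=1}^m(1-ts_k)$. From the identity $c_i^2=(1-ts_i)-(1-t)s_i$ we obtain
\[
\sum_{i=1}^mc_i^2Q_i(t)=mH(t)+(1-t)H'(t).
\]
We integrate over $[0,1]$, by parts in the last term, and use that $H(0)=1$. This gives $\sum_ic_i^2\beta_i=(m+1)\int_0^1H\,dt-1$, that is,
\[
\frac{\tr R}{m+1}=1-\int_0^1H(t)\,dt=:\kappa.
\]

It remains to prove that $\lambda_i^+\le\kappa$. Fix $i$, and write $c:=c_i$, $\beta:=\beta_i$ and $\gamma:=\int_0^1tQ_i(t)\,dt$. Since $H=(1-ts_i)Q_i$, we have $\kappa=1-\beta+(1-c^2)\gamma$. Therefore
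\begin{equation}\label{GAP}
\begin{split}
2(\kappa-\lambda_i^+)&=1-2\beta+c^2\beta-c(1-\beta)+2(1-c^2)\gamma\\
&=(1-c)\Big((1-\beta)-(1+c)(\beta-2\gamma)\Big).
\end{split}
\end{equation}
If $\beta\le2\gamma$, this quantity is nonnegative. Otherwise, the last factor in \eqref{GAP} is at least
\[
(1-\beta)-2(\beta-2\gamma)=1-3\beta+4\gamma=\int_0^1(3-4t)\big(1-Q_i(t)\big)\,dt.
\]
On $[0,1]$, the polynomial $Q_i$ is a product of nonnegative and nonincreasing affine functions, so it is convex. Moreover $Q_i\le Q_i(0)=1$. Hence Lemma~\ref{CONCAVE} applies to $f:=1-Q_i$, and the last integral is nonnegative. This completes the proof of \eqref{PINCH}.
\end{proof}

\section{Proof of Theorem~\ref{KERNEL}}\label{SEC-KER}

The differential of $K_r$ is the symmetric matrix
\begin{equation}\label{DK}
DK_r(z)=\frac1{(|z|^2+r^2)^{(m+1)/2}}\left(I-(m+1)\frac{z\otimes z}{|z|^2+r^2}\right),
\end{equation}
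which is even in $z$. We first check that it is positive definite as a convolution kernel.

\begin{lemma}\label{POSDEF}
Let $V$ be a compactly supported $m$-varifold in $\R^N$, and let $v:\G\to\R^N$ be continuous.

Then
\[
\iint v(S)\cdot DK_r(x-y)\,v(T)\,dV(x,S)\,dV(y,T)\ge0.
\]
\end{lemma}

\begin{proof}
For $t>0$, let $k_t(z):=z\,e^{-t|z|^2}$. By the definition of the Gamma function,
\begin{equation}\label{MIX}
K_r(z)=\frac1{\Gamma\big(\frac{m+1}2\big)}\int_0^{+\infty}k_t(z)\,t^{(m-1)/2}e^{-tr^2}\,dt.
\end{equation}
The matrices $Dk_t(z)$ are bounded uniformly in $t$ and $z$. We may thus differentiate \eqref{MIX} under the integral sign and use Fubini's theorem. So it suffices to prove the claim with $k_t$ in place of $K_r$.

We have $e^{-t|z|^2}=\int e^{i\xi\cdot z}\,d\pi_t(\xi)$ for a Gaussian probability measure $\pi_t$. Hence
\[
Dk_t(z)=-\frac1{2t}D^2\big(e^{-t|z|^2}\big)=\frac1{2t}\int\xi\otimes\xi\;e^{i\xi\cdot z}\,d\pi_t(\xi).
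\]
The double integral with $k_t$ is therefore equal to
\[
\frac1{2t}\int\left|\int\big(\xi\cdot v(S)\big)\,e^{i\xi\cdot x}\,dV(x,S)\right|^2d\pi_t(\xi)\ge0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{KERNEL}]
The field $K_r*\|V\|$ is smooth, and it is admissible because $V$ has compact support. Since $DK_r$ is even, exchanging the two variables gives
\[
\begin{split}
\delta V\big(K_r*\|V\|\big)&=\iint S:DK_r(x-y)\,dV(x,S)\,dV(y,T)\\
&=\iint\frac{S+T}2:DK_r(x-y)\,dV(x,S)\,dV(y,T).
\end{split}
\]
We split $(S+T)/2$ according to \eqref{DEFR}. By the symmetry of $DK_r$ and Lemma~\ref{POSDEF}, each term $v_\ell(S)\odot v_\ell(T)$ gives a nonnegative contribution. Thus
\begin{equation}\label{REM}
\delta V\big(K_r*\|V\|\big)\ge\iint R(S,T):DK_r(x-y)\,dV(x,S)\,dV(y,T).
\end{equation}
By \eqref{PINCH}, the matrix $R=R(S,T)$ satisfies $(m+1)\,z\cdot Rz\le|z|^2\tr R$. Using \eqref{DK}, we conclude that
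\[
R:DK_r(z)\ge\frac{\tr R}{(|z|^2+r^2)^{(m+1)/2}}\left(1-\frac{|z|^2}{|z|^2+r^2}\right)\ge\frac{r^2\,|S-T|^2}{2\,(|z|^2+r^2)^{(m+3)/2}}.
\]
Together with \eqref{REM}, this proves \eqref{MAIN}.
\end{proof}

We will use Theorem~\ref{KERNEL} in the following form.

\begin{corollary}\label{USE}
Let $W$ be a compactly supported $m$-varifold in $\R^N$ with bounded first variation, and let $r>0$.

Then, with $C_m:=2\cdot5^{(m+3)/2}$,
\begin{equation}\label{USE1}
\iint_{\{|x-y|<2r\}}|S-T|^2\,dW(x,S)\,dW(y,T)\le C_m\,r^{m+1}\,\delta W\big(K_r*\|W\|\big).
\end{equation}
Moreover,
\begin{equation}\label{USE2}
\delta W\big(K_r*\|W\|\big)\le m\int\left(\int_r^{+\infty}\frac{\|W\|(B_t(x))}{t^{m+1}}\,dt\right)d\|\delta W\|(x).
\end{equation}
\end{corollary}

\begin{proof}
To obtain \eqref{USE1}, restrict the integral in \eqref{MAIN} to $\{|x-y|<2r\}$. For \eqref{USE2}, observe that
\[
|K_r(z)|\le\max\{|z|,r\}^{-m}=m\int_{\max\{|z|,r\}}^{+\infty}\frac{dt}{t^{m+1}},
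\]
and apply Fubini's theorem.
\end{proof}

\section{Proof of Theorems~\ref{UNIQUE} and~\ref{RATES}}\label{SEC-UNI}

From now on we write $\mu:=\|V\|$ and $\sigma:=\|\delta V\|$. We will use the monotonicity inequality (see \cite[5.1]{All72}): if $0<t<t'$ and $B_{t'}(x)\subset\Omega$, then
\begin{equation}\label{MONO}
\frac{\mu(B_t(x))}{t^m}\le\frac{\mu(B_{t'}(x))}{(t')^m}+\int_t^{t'}\frac{\sigma(B_u(x))}{u^m}\,du.
\end{equation}
For a smooth function $\varphi\ge0$, we denote by $\varphi V$ the varifold $\varphi(x)\,dV(x,S)$. By the product rule,
\begin{equation}\label{PROD}
\delta(\varphi V)(X)=\delta V(\varphi X)-\int X\cdot S\nabla\varphi\,dV(x,S).
\end{equation}

We measure the oscillation of the planes of $V$ in a ball by
\[
\mathcal O(x,t):=\frac1{t^{2m}}\iint_{\{y,z\in B_t(x)\}}|S-T|^2\,dV(y,S)\,dV(z,T).
\]
For each fixed $T$, the integral in $(y,S)$ is at least $t^mE(x,t)$. Hence
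\begin{equation}\label{EO}
\frac{\mu(B_t(x))}{t^m}\,E(x,t)\le\mathcal O(x,t).
\end{equation}

\subsection{Removing the balls of large mass}
The right-hand side of \eqref{USE2} is useful only when the mass of balls is under control, which need not be the case if the first variation is merely a measure. We therefore cut away the balls of large mass. Thanks to \eqref{MONO}, the first variation created in this way is bounded by the original one.

\begin{lemma}\label{CUT}
Let $V$ be a compactly supported $m$-varifold in $\R^N$ with bounded first variation. Given $\e\in(0,1)$ and $M>0$, let
\begin{equation}\label{AM}
A_M:=\big\{x\in\R^N:\mu(B_t(x))\le Mt^{m-\e}\mbox{ for all }t>0\big\}.
\end{equation}

Then there exists $C>0$, depending only on $m$ and $\e$, with the following property. For every $r>0$ there is a smooth function $\varphi:\R^N\to[0,1]$ such that
\begin{enumerate}
\item[(i)] $\varphi=1$ in $B_r(x)$ for every $x\in A_M$;
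\item[(ii)] $\|\varphi V\|(B_t(z))\le CMt^{m-\e}$ for every $z\in\R^N$ and $t\ge r$;
\item[(iii)] $\|\delta(\varphi V)\|(\R^N)\le C\sigma(\R^N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L:=22^mM$, and call a radius dyadic if it equals $2^jr$ for some integer $j\ge0$. Let $Z$ be the set of points $z$ such that $\mu(B_t(z))>Lt^{m-\e}$ for some dyadic $t$, and let $t_z$ be the largest such $t$. Since $\mu$ is finite and compactly supported, the radii $t_z$ are uniformly bounded and $Z$ is bounded.

For $z\in Z$, we apply \eqref{MONO} with the radii $t_z$ and $2t_z$. By the maximality of $t_z$,
\[
Lt_z^{-\e}\le L(2t_z)^{-\e}+t_z^{1-m}\sigma(B_{2t_z}(z)),
\]
that is,
\begin{equation}\label{PAY}
(1-2^{-\e})\,L\,t_z^{m-1-\e}\le\sigma(B_{2t_z}(z)).
\end{equation}

By Vitali's covering lemma, there are points $z_i\in Z$, with radii $t_i:=t_{z_i}$, such that the balls $B_{2t_i}(z_i)$ are disjoint and the balls $B_{10t_i}(z_i)$ cover $Z$. These points are finitely many, because $t_i\ge r$. We choose smooth functions $\varphi_i:\R^N\to[0,1]$ with $\varphi_i=0$ in $B_{10t_i}(z_i)$, $\varphi_i=1$ outside $B_{20t_i}(z_i)$ and $|\nabla\varphi_i|\le1/t_i$. We then set $\varphi:=\prod_i\varphi_i$.

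Let $x\in A_M$. If $B_r(x)$ met some $B_{20t_i}(z_i)$, then $B_{t_i}(z_i)\subset B_{22t_i}(x)$. This would give $\mu(B_{t_i}(z_i))\le Lt_i^{m-\e}$, against the definition of $t_i$. Hence (i) holds.

Let now $t\ge r$, and suppose that $B_t(z)$ contains a point $y$ with $\varphi(y)>0$. Then $y\notin Z$, and $B_t(z)\subset B_{t'}(y)$ for a dyadic radius $t'\in[2t,4t)$. Therefore $\mu(B_t(z))\le L(4t)^{m-\e}$, which proves (ii).

Finally, by the maximality of $t_i$, by \eqref{PAY}, and by the disjointness of the balls $B_{2t_i}(z_i)$,
\[
\int|\nabla\varphi|\,d\mu\le\sum_i\frac{\mu(B_{32t_i}(z_i))}{t_i}\le32^m\sum_iLt_i^{m-1-\e}\le\frac{32^m}{1-2^{-\e}}\,\sigma(\R^N).
\]
This and \eqref{PROD} yield (iii).
\end{proof}

Combining this cutoff with the kernel inequality, we can bound the oscillation on any family of disjoint balls of equal radius.

\begin{proposition}\label{PACK}
In the setting of Lemma~\ref{CUT}, let $r>0$, and let $x_1,\dots,x_n\in A_M$ be such that the balls $B_r(x_i)$ are disjoint.

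Then, for some $C>0$ depending only on $m$ and $\e$,
\[
\sum_{i=1}^n\mathcal O(x_i,r)\le CM\sigma(\R^N)\,r^{1-m-\e}.
\]
\end{proposition}

\begin{proof}
Let $W:=\varphi V$, with $\varphi$ given by Lemma~\ref{CUT}. By property (i) and \eqref{USE1},
\[
r^{2m}\sum_{i=1}^n\mathcal O(x_i,r)\le\iint_{\{|x-y|<2r\}}|S-T|^2\,dW\,dW\le C_m\,r^{m+1}\,\delta W\big(K_r*\|W\|\big).
\]
By \eqref{USE2} and properties (ii) and (iii), the last factor is at most $CM\sigma(\R^N)\,r^{-\e}$.
\end{proof}

\subsection{The exceptional sets}
Let $V$ be as in Theorem~\ref{UNIQUE}. For $\alpha\in(0,1/2)$, we define $\Sigma_\alpha$ as the set of points $x\in\Omega$ at which at least one of the two conditions
\begin{equation}\label{GOOD1}
\limsup_{t\searrow0}\frac{\sigma(B_t(x))}{t^{m-1+2\alpha}}<+\infty
\end{equation}
and
\begin{equation}\label{GOOD2}
\limsup_{t\searrow0}\frac{\mathcal O(x,t)}{t^{2\alpha}}<+\infty
\end{equation}
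fails. If \eqref{GOOD1} holds, then by \eqref{MONO} the function
\[
t\mapsto\frac{\mu(B_t(x))}{t^m}+\int_0^t\frac{\sigma(B_u(x))}{u^m}\,du
\]
is finite and nondecreasing for small $t$. Consequently,
\begin{equation}\label{DENS}
\mbox{$\Theta(x)$ exists and is finite whenever \eqref{GOOD1} holds.}
\end{equation}

\begin{lemma}\label{DIM}
The Hausdorff dimension of $\Sigma_\alpha$ is at most $m-1+2\alpha$.
\end{lemma}

\begin{proof}
Conditions \eqref{GOOD1} and \eqref{GOOD2} are local, and $\Omega$ is a countable union of relatively compact open subsets. After multiplying $V$ by a cutoff function equal to $1$ on one of these subsets, we may assume, by \eqref{PROD}, that $V$ has compact support and bounded first variation in $\R^N$.

For a finite measure $\sigma$ and $d>0$, the set where $\limsup_{t\searrow0}t^{-d}\sigma(B_t(x))=+\infty$ is $\cH^d$-null (see \cite[\S3]{Sim83}). So the set where \eqref{GOOD1} fails has dimension at most $m-1+2\alpha$.

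Fix $\e\in(0,1)$. By \eqref{DENS} and the finiteness of $\mu$, every point satisfying \eqref{GOOD1} belongs to the set $A_M$ in \eqref{AM}, for some integer $M$. Let $r_j:=2^{-j}$ and
\[
Y_{M,j}:=\{x\in A_M:\mathcal O(x,r_j)>r_j^{2\alpha}\}.
\]
Since $\mathcal O(x,t)\le4^m\mathcal O(x,r_j)$ for $t\in[r_{j+1},r_j]$, a point of $A_M$ at which \eqref{GOOD2} fails belongs to $Y_{M,j}$ for infinitely many $j$.

By Proposition~\ref{PACK}, a subset of $Y_{M,j}$ whose points are at mutual distance at least $2r_j$ has at most $C'r_j^{1-m-2\alpha-\e}$ elements, with $C'$ independent of $j$. The balls of radius $2r_j$ centered at a maximal such subset cover $Y_{M,j}$. If $d>m-1+2\alpha+\e$, then
\[
\sum_{j=1}^{+\infty}r_j^{1-m-2\alpha-\e}\,r_j^d<+\infty,
\]
and therefore the set of points lying in infinitely many $Y_{M,j}$ is $\cH^d$-null. We conclude by taking the union over $M$ and letting $\e\searrow0$.
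\end{proof}

Outside $\Sigma_\alpha$, the approximating planes converge geometrically fast, and this determines the blow-up.

\begin{lemma}\label{BLOW}
Let $x\in\Omega\setminus\Sigma_\alpha$ be such that $\Theta(x)>0$.

Then $V$ has a tangent plane $T_x$ at $x$, and \eqref{DECAY} holds.
\end{lemma}

\begin{proof}
In this proof $t$ is small and the constants may depend on $x$. Let $P_t\in\G$ attain the minimum in the definition of $E(x,t)$. Since $\Theta(x)>0$, \eqref{EO} and \eqref{GOOD2} give $E(x,t)\le Ct^{2\alpha}$. For $t'\in[t/2,t]$, we integrate the inequality $|P_t-P_{t'}|^2\le2|S-P_t|^2+2|S-P_{t'}|^2$ over $B_{t'}(x)\times\G$ and find that
\[
|P_t-P_{t'}|^2\,\mu(B_{t'}(x))\le Ct^{m+2\alpha}.
\]
Thus $|P_t-P_{t'}|\le Ct^\alpha$. Summing over dyadic scales, we see that $P_t$ converges to some $T_x\in\G$, with $|P_t-T_x|\le Ct^\alpha$. Since $\mu(B_t(x))\le Ct^m$, this gives \eqref{DECAY}.

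By \eqref{DENS}, the varifolds $V_{x,t}$ have locally bounded mass as $t\searrow0$. It is therefore enough to identify an arbitrary subsequential limit $W$. Such a limit satisfies
\begin{equation}\label{CONE}
\|W\|(B_\rho)=\Theta(x)\,\omega_m\rho^m\qquad\mbox{for all }\rho>0.
\end{equation}
It is stationary, since $\|\delta V_{x,t}\|(B_\rho)=t^{1-m}\sigma(B_{\rho t}(x))\to0$ by \eqref{GOOD1}. By \eqref{DECAY}, it is concentrated on $\R^N\times\{T_x\}$.

Testing $\delta W=0$ with the fields $\psi e$, for $e\in T_x$ and $\psi\in C^1_c(\R^N)$, we get $\int e\cdot\nabla\psi\,d\|W\|=0$. So $\|W\|$ is invariant under the translations along $T_x$. It is thus the product of the Lebesgue measure of $T_x$ and a Radon measure $\lambda$ on $T_x^\perp$. Then \eqref{CONE} becomes
\[
\int\left(1-\frac{|z|^2}{\rho^2}\right)_+^{m/2}d\lambda(z)=\Theta(x)\qquad\mbox{for all }\rho>0.
\]
Letting $\rho\searrow0$ and $\rho\to+\infty$, we obtain $\lambda(\{0\})=\lambda(T_x^\perp)=\Theta(x)$. Hence $W=\Theta(x)\,\mathbf v(T_x)$.
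\end{proof}

\begin{proof}[Proof of Theorem~\ref{RATES}]
It suffices to combine \eqref{DENS} with Lemmata~\ref{DIM} and~\ref{BLOW}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{UNIQUE}]
We set
\begin{equation}\label{SIGMA}
\Sigma:=\bigcap_{n\ge3}\Sigma_{1/n}.
\end{equation}
By Lemma~\ref{DIM}, the dimension of $\Sigma$ is at most $m-1$. Every point of $\Omega\setminus\Sigma$ lies outside some $\Sigma_{1/n}$, and so \eqref{DENS} and Lemma~\ref{BLOW} apply to it.
\end{proof}

\section{Proof of Theorem~\ref{COVER}}\label{SEC-COV}

We divide the good points into countably many sets on which all the estimates are uniform. Fix $\alpha\in(0,1/2)$. For positive integers $k$ and $l$, let $F_{k,l}$ be the set of points $x\in\Omega\setminus\Sigma_\alpha$ with $\Theta(x)>0$ and $B_{1/l}(x)\subset\Omega$ such that, for all $t\in(0,1/l]$,
\begin{gather}
\mu(B_t(x))\ge\frac{t^m}k,\label{F1}\\
t\,\sigma(B_t(x))+\int_{B_t(x)\times\G}|S-T_x|\,dV(z,S)\le k\,t^{m+\alpha},\label{F2}\\
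\mu\Big(\Big\{z\in B_t(x):|T_x^\perp(z-x)|\ge\frac t4\Big\}\Big)\le\frac{t^m}{2\cdot8^mk}.\label{F3}
\end{gather}
Every $x\in\Omega\setminus\Sigma_\alpha$ with $\Theta(x)>0$ belongs to some $F_{k,l}$. Indeed, by \eqref{GOOD1}, \eqref{DECAY} and the Cauchy--Schwarz inequality, there is $k$ such that \eqref{F1} and \eqref{F2} hold for small $t$. For this $k$, condition \eqref{F3} also holds for small $t$, because $T_x$ is the tangent plane at $x$.

\begin{lemma}\label{WHIT}
There exists $C>0$, depending only on $m$ and $k$, such that, for all $x,y\in F_{k,l}$ with $\rho:=|x-y|\le1/(2l)$,
\[
|T_x-T_y|\le C\rho^\alpha\qquad\mbox{and}\qquad|T_x^\perp(y-x)|\le C\rho^{1+\frac\alpha{m+1}}.
\]
\end{lemma}

\begin{proof}
We may assume that $\rho>0$. Since $B_\rho(y)\subset B_{2\rho}(x)$, conditions \eqref{F1} and \eqref{F2} give
\[
\frac{\rho^m}k\,|T_x-T_y|\le\int_{B_\rho(y)\times\G}\big(|S-T_x|+|S-T_y|\big)\,dV\le k(2\rho)^{m+\alpha}+k\rho^{m+\alpha},
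\]
which is the first estimate.

For the second one, suppose that $h:=|T_x^\perp(y-x)|$ is positive, and note that $h\le\rho$. We slide a small ball parallel to $T_x$, from $y$ to the point above $x$, and follow its mass. Let $e:=T_x(y-x)$. Let $\psi\in C^\infty_c(B_{1/2},[0,1])$ satisfy $\psi=1$ in $B_{1/4}$ and $|\nabla\psi|\le5$. For $u\in[0,1]$ we set
\[
\psi_u(z):=\psi\Big(\frac{z-y+ue}h\Big)\qquad\mbox{and}\qquad f(u):=\int\psi_u\,d\mu.
\]
Each $\psi_u$ is supported in $B_{2\rho}(x)$.

By \eqref{F1} at the point $y$, we have $f(0)\ge(h/4)^m/k$. The support of $\psi_1$ is contained in $\{z\in B_{2h}(x):|T_x^\perp(z-x)|\ge h/2\}$. Hence \eqref{F3}, with $t:=2h$, gives $f(1)\le(h/4)^m/(2k)$. As a result,
\begin{equation}\label{LOSS}
f(0)-f(1)\ge\frac{h^m}{2\cdot4^mk}.
\end{equation}
On the other hand, since $T_xe=e$,
\[
f'(u)=\int e\cdot\nabla\psi_u\,d\mu=\delta V(\psi_ue)+\int(T_x-S)e\cdot\nabla\psi_u\,dV(z,S).
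\]
Using \eqref{F2} and the bounds $|e|\le\rho$ and $h\le\rho$, we infer that
\[
|f'(u)|\le\rho\,\sigma(B_{2\rho}(x))+\frac{5\rho}h\int_{B_{2\rho}(x)\times\G}|S-T_x|\,dV\le\frac{C\rho^{m+1+\alpha}}h.
\]
Comparing with \eqref{LOSS}, we obtain $h^{m+1}\le C\rho^{m+1+\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{COVER}]
We take $\Sigma$ as in \eqref{SIGMA}. It is enough to cover the set $F:=F_{k,l}$, for fixed $\alpha=1/n$, $k$ and $l$. By the Lindel\"of property, it is also enough to do so in a neighborhood of a given point $x_0\in F$.

Let $P:=T_{x_0}$ and $\vartheta:=\alpha/(m+1)$. By Lemma~\ref{WHIT}, there is a ball $U$ centered at $x_0$, of diameter at most $1/(2l)$, such that
\[
|T_x-P|\le\frac14\qquad\mbox{and}\qquad|T_x^\perp(y-x)|\le\frac{|y-x|}4\qquad\mbox{for all }x,y\in F\cap U.
\]
Then $|P^\perp(y-x)|\le|y-x|/2$, and so $|y-x|\le2|Py-Px|$. Hence $F\cap U$ is the graph of a map $g$ from a bounded subset of $P$ to $P^\perp$. Likewise, each $T_x$ is the graph of a linear map $L_x:P\to P^\perp$ of operator norm at most $1$, which depends on $T_x$ in a Lipschitz way. In these terms, Lemma~\ref{WHIT} states that
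\[
|L_x-L_y|\le C|Px-Py|^\vartheta
\]
and
\[
|g(Py)-g(Px)-L_x(Py-Px)|\le C|Px-Py|^{1+\vartheta}.
\]
The data, and these inequalities, extend by continuity to the closure of the domain of $g$. They are the hypotheses of Whitney's extension theorem \cite[Chapter~VI, Theorem~4]{Ste70}, which provides an extension of $g$ of class $C^{1,\vartheta}$ on $P$, with differential $L_x$ at $Px$. Its graph is the required submanifold.
\end{proof}

\section{Proof of Theorem~\ref{STAT} and Corollary~\ref{COUNT}}\label{SEC-STAT}

Let $V$ be as in Theorem~\ref{STAT}, with $\mu$ extended by zero outside $B_4$. In this section, $C$ depends only on $m$. By \eqref{MONO},
\begin{equation}\label{GROWTH}
\mu(B_t(x))\le\Lambda\min\{t,1\}^m\qquad\mbox{for all }x\in B_3\mbox{ and }t>0.
\end{equation}
A direct application of Corollary~\ref{USE} gives \eqref{HALF} up to a logarithm. From this we first derive an integral bound, which will then allow us to remove the logarithm.

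\begin{lemma}\label{FIRST}
We have
\[
\iint_{\{x,y\in B_2,\ x\ne y\}}\frac{|S-T|}{|x-y|^m}\,dV(x,S)\,dV(y,T)\le C\Lambda^2.
\]
\end{lemma}

\begin{proof}
Let $\varphi\in C^\infty_c(B_3,[0,1])$ satisfy $\varphi=1$ in $B_2$ and $|\nabla\varphi|\le2$, and let $W:=\varphi V$. By \eqref{PROD}, the measure $\|\delta W\|$ is supported in $B_3$ and has mass at most $2\Lambda$. Let $r\in(0,1]$ and
\[
\Delta_r:=\{x,y\in B_2,\ |x-y|<2r\}.
\]
From Corollary~\ref{USE} and \eqref{GROWTH} we get
\[
\iint_{\Delta_r}|S-T|^2\,dV\,dV\le C\Lambda^2r^{m+1}\Big(1+\log\frac1r\Big)\le C\Lambda^2r^{m+\frac12}.
\]
Again by \eqref{GROWTH}, the measure of $\Delta_r$ with respect to $V\times V$ is at most $C\Lambda^2r^m$. The Cauchy--Schwarz inequality then gives
\[
\iint_{\Delta_r}|S-T|\,dV\,dV\le C\Lambda^2r^{m+\frac14}.
\]
Thus the pairs with $r\le|x-y|<2r$ contribute at most $C\Lambda^2r^{1/4}$ to the integral in the statement, and we can sum over $r=2^{-j}$ with $j\ge0$. The pairs with $|x-y|\ge2$ contribute at most $C\Lambda^2$, since $|S-T|^2\le2m$.
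\end{proof}

\begin{proof}[Proof of Theorem~\ref{STAT}]
We now take $\varphi\in C^\infty_c(B_2,[0,1])$ with $\varphi=1$ in $B_1$ and $|\nabla\varphi|\le2$, and we set $W:=\varphi V$. In view of \eqref{USE1}, it suffices to show that
\begin{equation}\label{GOAL}
\delta W\big(K_r*\|W\|\big)\le C\Lambda^2\qquad\mbox{for all }r>0.
\end{equation}
By \eqref{PROD} and the stationarity of $V$,
\[
\delta W\big(K_r*\|W\|\big)=-\iint\varphi(y)\,K_r(x-y)\cdot S\nabla\varphi(x)\,dV(x,S)\,dV(y,T)=J_1+J_2,
\]
where $J_1$ and $J_2$ are obtained by replacing the matrix $S$ with $S-T$ and with $T$, respectively. Since $K_r(0)=0$ and $|K_r(z)|\le|z|^{-m}$, Lemma~\ref{FIRST} gives $|J_1|\le C\Lambda^2$.

To estimate $J_2$, we use stationarity in the other variable. The function
\[
g(z):=\int_{|z|}^4\frac{u\,du}{(u^2+r^2)^{(m+1)/2}}
\]
is smooth and satisfies $\nabla g=-K_r$. For fixed $x$ and $e\in\R^N$, we test $\delta V=0$ with the field $y\mapsto\varphi(y)\,g(x-y)\,e$ and obtain
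\[
-\int\varphi(y)\,K_r(x-y)\cdot Te\,dV(y,T)=\int g(x-y)\,\nabla\varphi(y)\cdot Te\,dV(y,T).
\]
We choose $e:=\nabla\varphi(x)$ and integrate in $x$. For $x,y\in B_2$ we have $0\le g(x-y)\le\int_{|x-y|}^4u^{-m}\,du$. Hence, by Fubini's theorem and \eqref{GROWTH},
\[
|J_2|\le4\int_{B_2}\int_{B_2}g(x-y)\,d\mu(y)\,d\mu(x)\le4\int_{B_2}\int_0^4\frac{\mu(B_u(x))}{u^m}\,du\,d\mu(x)\le16\Lambda^2.
\]
This establishes \eqref{GOAL}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{COUNT}]
For every $(x,S)\in B_{1/2}\times\G$,
\[
E(x,r)\le\frac1{r^m}\int_{B_r(x)\times\G}|T-S|^2\,dV(y,T).
\]
Integrating with respect to $V$ and using \eqref{HALF}, we obtain (i).

If $x\in X$, then $\mu(B_r(x))\ge\omega_mr^m$ by \eqref{MONO}, and so $\mathcal O(x,r)\ge\omega_mE(x,r)$ by \eqref{EO}. Let $x_1,\dots,x_n$ be points of the set in (ii), at mutual distance at least $2r$. The balls $B_r(x_i)$ are disjoint and contained in $B_1$. Therefore \eqref{HALF}, applied with $2r$, gives
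\[
n\,\omega_m\,\e\,r^{2m}\le r^{2m}\sum_{i=1}^n\mathcal O(x_i,r)\le C\Lambda^2r^{m+1}.
\]
Taking a maximal family of such points, we obtain (ii).

Finally, the set in (iii) is contained in the increasing union of the sets
\[
X_j:=\{x\in X:E(x,t)\ge\e\mbox{ for all }t\in(0,1/j]\},\qquad j\ge2.
\]
Letting $r\searrow0$ in (ii), we find that $\cH^{m-1}(X_j)\le C\Lambda^2\e^{-1}$ for every $j$, and (iii) follows.
\end{proof}

\appendix

\section{Optimality of Theorems~\ref{RATES} and~\ref{STAT}}\label{APP}

Both examples are superpositions of affine hyperplanes of $\R^{m+1}\subset\R^N$, and so they are stationary. For $u\in\R$, we set
\[
P_u:=\{x\in\R^{m+1}:x_{m+1}=u\}\qquad\mbox{and}\qquad P'_u:=\{x\in\R^{m+1}:x_1=u\}.
\]
Note that $|P_0-P'_0|^2=2$.

We start with Theorem~\ref{RATES}. Given $d\in(0,2\alpha)$, let $\mathcal C\subset\R$ be a self-similar Cantor set of dimension $d$, and let $\nu$ be its natural probability measure. Thus $\nu((u-t,u+t))$ is comparable to $t^d$ for $u\in\mathcal C$ and $t\in(0,1]$. Consider
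\[
V:=\mathbf v(P_0)+\int\mathbf v(P'_u)\,d\nu(u).
\]
If $x\in\mathcal C\times\R^{m-1}\times\{0\}$, the mass of the second summand in $B_t(x)$ is comparable to $t^{m+d}$. Hence $V$ has the tangent plane $P_0$ at $x$, and the integral in \eqref{DECAY} is comparable to $t^{m+d}$. So \eqref{DECAY} fails on a set of dimension $m-1+d$, and $d$ can be taken arbitrarily close to $2\alpha$.

As for Theorem~\ref{STAT}, given an integer $k\ge1$, consider the integral varifold
\[
V:=\sum_{i=1}^k\Big(\mathbf v\big(P_{i/(4k)}\big)+\mathbf v\big(P'_{i/(4k)}\big)\Big).
\]
Its mass $\Lambda$ in $B_4$ is comparable to $k$. There are $k^2$ pairs of orthogonal hyperplanes, and each pair meets along an $(m-1)$-dimensional affine subspace passing through $B_{1/2}$. For $r\le1/4$, each pair contributes at least $c\,r^{m+1}$ to the left-hand side of \eqref{HALF}, with $c>0$ depending only on $m$. The two sides of \eqref{HALF} are therefore comparable, uniformly in $k$ and in $r\in(0,1/4]$.

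\end{document}
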